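\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Definition}{Definition}
\newtheorem*{Example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Lebesgue spectrum for special flows]{Lebesgue spectrum and a spectral transition for special flows over two--dimensional rotations}
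\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectrum of special flows over rotations of $\T^2$ under piecewise $C^2$ roof functions $f$ with $\int f_x\neq0\neq\int f_y$. For every such $f$ and almost every rotation, the flow has countable Lebesgue spectrum outside a bounded interval of frequencies. This answers a question of Fr\k{a}czek and Lema\'nczyk. The same holds for a set of rotations with bounded partial quotients which has full Hausdorff dimension. If the jumps of $f$ vary continuously along the lines of discontinuity, then for almost every rotation the spectrum near zero is purely singular. In particular, typical flows under linear roof functions have singular continuous spectrum at low frequencies and countable Lebesgue spectrum at high frequencies.
\end{abstract}

\maketitle

\section{Introduction}
Special flows over circle rotations under piecewise smooth functions with non-zero mean slope were introduced by von Neumann \cite{vN} as examples of flows with continuous spectrum. They are never mixing \cite{Ko}, and their spectrum is always singular \cite{FL1}.

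Fr\k{a}czek and Lema\'nczyk \cite{FL2} began the study of the two-dimensional counterparts of these flows. The base is now a rotation $T(x,y)=(x+\alpha,y+\beta)$. The roof function $f$ is of class $C^2$ away from finitely many horizontal and vertical lines, and the \emph{strong von Neumann condition} reads
\begin{equation}\label{vN}
A:=\int_{\T^2}f_x\,dx\,dy\neq0\quad\text{and}\quad B:=\int_{\T^2}f_y\,dx\,dy\neq0 .
\end{equation}
They proved that the special flow $T^f$ is weakly mixing over every ergodic rotation and mixing over certain rotations with unbounded partial quotients. For some roof functions over rotations with bounded partial quotients they established a weak Ratner property. They described as completely open the question whether a flow in their class can have an absolutely continuous spectral component \cite[Section 10]{FL2}.

We show that such a component is the rule. \emph{For every $f$ satisfying \eqref{vN} and almost every $(\alpha,\beta)$, the flow $T^f$ has countable Lebesgue spectrum on $\{|s|>s_0\}$} (Theorem~\ref{main}). There is no singular spectrum in this region, and $s_0$ depends only on $A$, $B$ and the number of lines of discontinuity. Nothing is assumed about the positions of the lines or the sizes of the jumps. Lebesgue components occur also over rotations with bounded partial quotients (Theorem~\ref{bounded}), hence among the flows with the weak Ratner property found in \cite{FL2}.

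The restriction to high frequencies cannot be removed. \emph{If the jumps of $f$ are continuous along the lines of discontinuity then, for almost every rotation, the spectrum is purely singular near zero} (Theorem~\ref{sing}). Thus already for
\[f(x,y)=a\{x\}+b\{y\}+c,\qquad ab\neq0,\]
the typical flow changes its spectral type as the frequency grows (Corollary~\ref{mixed}).

The closest earlier results concern exceptional rotations or unbounded roof functions. Over Liouville rotations of $\T^2$, Fayad constructed smooth mixing special flows \cite{Fa1}, some with singular spectrum \cite{Fa2}. Abdedou, Fayad and Kessi \cite{AFK} obtained countable Lebesgue spectrum under analytic functions over Liouville rotations of $\T^4$. Fayad, Forni and Kanigowski \cite{FFK} obtained it over circle rotations under functions with a strong power singularity. The proofs of Lebesgue spectrum in these papers rest on polynomial stretching of Birkhoff sums. This is not available here, since typically the oscillation of $f^{(n)}$ over the whole torus grows more slowly than any power of $n$.

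We will prove instead that for large $s$ the Fourier coefficients of $e^{2\pi isf^{(n)}}$ are square summable in $n$. For smooth circle cocycles of non-zero degree, Lebesgue spectrum comes from the linear growth of the derivative \cite{ILR}, \cite{Ti}. In the presence of jumps, integration by parts gives only a bound $O(1/|s|)$, with no decay in $n$ \cite{ILM}, \cite{FL2}. By an induction on scales we first show that the sum of squares over $n\leq N$ is $O(N^{\vep})$. This step uses one direction only, so it cannot yield convergence. The missing power of $N$ is gained on squares of side slightly larger than $1/N$, where the cancellations in the two directions turn out to be nearly independent.

For $f=f_1(x)+f_2(y)$ the transition can be thought of as a property of convolutions of two singular measures whose dimensions vary with $s$. A similar mechanism is known for the density of states of square Fibonacci Hamiltonians \cite{DGS}, \cite{FTY}. Our proofs use no product structure.

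\subsection{Plan of the paper}
Section~\ref{secnot} fixes notation. In Section~\ref{secbes} we prove a maximal Bessel inequality for exponentials of Birkhoff sums. Section~\ref{secshort} estimates oscillatory integrals over short segments, on average over the rotation. The Lebesgue component is obtained in Section~\ref{secleb} for almost every rotation and in Section~\ref{secbdd} for bounded partial quotients. Section~\ref{secsing} deals with low frequencies; its main theorem depends only on Section~\ref{secnot}. Some open problems are listed in Section~\ref{secrem}.

\section{Notation}\label{secnot}
We write $e(t)=e^{2\pi it}$, $z=(x,y)$, $\omega=(\alpha,\beta)$ and $Tz=z+\omega$. The distance from $t$ to $\Z$ is $\|t\|$, and $|\cdot|$ is the maximum norm of a vector. Birkhoff sums are defined for $n\in\Z$ by $f^{(0)}=0$ and $f^{(n+1)}=f^{(n)}+f\circ T^n$. The letter $N$ always denotes a power of $2$. The denominators $q_i$ of an irrational $\alpha$ satisfy
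\begin{equation}\label{cf}
\|k\alpha\|>1/(2q_i)\quad\text{for }0<k<q_i .
\end{equation}

\begin{Definition}
A function on $\T^2$ is \emph{piecewise $C^r$} if there are lines $x=a_j$ and $y=b_j$, $1\leq j\leq J$, such that its restriction to each of the resulting open rectangles extends to a $C^r$ function on the closed rectangle. We take it right-continuous in each variable. A \emph{roof function} is a piecewise $C^2$ function $f$ with $\inf f>0$. Its \emph{jumps} are
\[d_j(y)=f(a_j,y)-f(a_j-,y),\qquad d_j^*(x)=f(x,b_j)-f(x,b_j-).\]
\end{Definition}

A piecewise $C^1$ function $g$ satisfies $\|g(\cdot+h)-g\|_2^2\leq C|h|$, and hence
\begin{equation}\label{tail}
\sum_{|k|>L}|\wh g(k)|^2\leq C/L .
\end{equation}

Put $\bar f=\int f$. Let $\cd_N(\omega)$ be the supremum of $|\#\{0\leq k<n:k\omega\in Q\}-n\operatorname{area}Q|$ over $n\leq2N$ and rectangles $Q\subset\T^2$ with sides parallel to the axes. Integrating $f_x$, $f_y$ and $f_{xy}$, we can write $f$ as a superposition of indicators of such rectangles with finite total mass. Therefore
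\begin{equation}\label{koksma}
\|f^{(n)}-n\bar f\|_\infty\leq C\cd_N\quad\text{for }|n|\leq2N .
\end{equation}
The Erd\H{o}s--Tur\'an--Koksma inequality \cite{DT} gives
\begin{equation}\label{etk}
\cd_N\leq C+C\sum_{0<|k|\leq N}\frac{\min(N,\|k\cdot\omega\|^{-1})}{(1+|k_1|)(1+|k_2|)},\quad\text{so}\quad\int_{\T^2}\cd_N\,d\omega\leq C\log^3(2N).
\end{equation}

The special flow $T^f$ acts by $(z,r)\mapsto(z,r+t)$ on the quotient $X^f$ of $\T^2\times\R$ by the map $(z,r)\mapsto(Tz,r-f(z))$. We give $X^f$ the Lebesgue measure of $\{0\leq r<f(z)\}$. Put $U_tF=F\circ T^f_t$, and define spectral measures by $\langle U_tF,F\rangle=\int e(st)\,d\sigma_F(s)$. The \emph{spectrum on} an open set $O\subset\R$ is that of the restriction of $(U_t)$ to $\mathcal H(O)=\{F:\sigma_F(\R\setminus O)=0\}$. It is \emph{countable Lebesgue} if this restriction is unitarily equivalent to multiplication by $e(st)$ on $L^2(O,ds;\ell^2)$.

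For $m\in\Z^2$ and a Schwartz function $\psi$ on $\R$ let
\[F_{m,\psi}(z,r)=\sum_{n\in\Z}e(m\cdot T^nz)\,\psi(r-f^{(n)}(z)).\]
Periodization maps $L^2(\T^2\times(0,\sup f))$ continuously onto $L^2(X^f)$, so the $F_{m,\psi}$ with $\psi\in C_c^\infty(\R)$ span a dense subspace. A spectral multiplier $w\in C_c^\infty(\R)$ acts on $F_{m,\psi}$ by replacing $\wh\psi$ with $w\wh\psi$. Hence the $F_{m,\psi}$ with $\wh\psi\in C_c^\infty(O)$ span a dense subspace of $\mathcal H(O)$. Unfolding the integral gives
\begin{equation}\label{corr}
\langle U_tF_{m,\psi},F_{m',\psi}\rangle=\sum_{n\in\Z}e(nm\cdot\omega)\,\rho_{n,m-m'}(t),
\end{equation}
where
\[\rho_{n,l}(t)=\int_{\T^2}\int_\R e(l\cdot z)\,\psi(r+t-f^{(n)}(z))\,\overline{\psi(r)}\,dr\,dz .\]
With the notation $u_n=u_{n,s}=e(sf^{(n)})$ we have
\begin{equation}\label{rhohat}
\wh\rho_{n,l}(s)=|\wh\psi(s)|^2\,\overline{\wh u_{n,s}(l)} .
\end{equation}

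\section{A maximal Bessel inequality}\label{secbes}
In this section we show that exponentials of Birkhoff sums with large mean slope are almost orthogonal. For a finite interval $I\subset\Z$, let $\cm_I(c_n)$ be the maximum of $|\sum_{n\in I'}c_n|$ over subintervals $I'\subset I$. Write $\|w\|_{BV}=\sup|w|+\operatorname{Var}w$. Summation by parts gives
\begin{equation}\label{abel}
\cm_I(w_nc_n)\leq\|w\|_{BV}\,\cm_I(c_n).
\end{equation}
The first lemma is a maximal form of Gallagher's lemma \cite{Ga}, obtained by the Rademacher--Menshov argument.

\begin{Lemma}\label{gall}
Let $I$ be the union of at most $K$ consecutive blocks $I_b$ of length $L$, where $K\geq2$ and the last block may be shorter. Then, with an absolute constant $C$,
\[L\int_{-1/L}^{1/L}\cm_I(c_ne(n\theta))^2\,d\theta\leq C\log^2K\sum_b\cm_{I_b}(c_n)^2 .\]
\end{Lemma}

\begin{proof}
We may assume that $I_b=[bL,(b+1)L)$. Put $\theta=t/L$. A subinterval of $I$ consists of at most two parts of blocks and $O(\log K)$ dyadic runs of full blocks. By \eqref{abel}, a part of $I_b$ contributes at most $(1+2\pi)\cm_{I_b}(c_n)$. The sum over a run $\mathcal R$ equals
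\[\sum_{p\geq0}\frac{(2\pi it)^p}{p!}\sum_{b\in\mathcal R}e(bt)\sum_{n\in I_b}c_n\Big(\frac nL-b\Big)^p .\]
The innermost sum is at most $2\cm_{I_b}(c_n)$ in modulus. By Parseval's identity, the squared $L^2(-1,1)$ norm of the whole expression is at most $C\sum_{b\in\mathcal R}\cm_{I_b}(c_n)^2$. Each block belongs to $O(\log K)$ dyadic runs, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{Definition}
A sequence of functions $\varphi_k:\R\to\R$, $k\geq0$, is \emph{$(\alpha,K)$--admissible} if there are real numbers $t_1,\ldots,t_J$, $\sigma$, $C_0\geq1$ and $\ell\in\N$ such that $|\sigma|\geq2K$, each $\varphi_k$ is $C^1$ off $\{t_1,\ldots,t_J\}-k\alpha+\Z$, and
\[|\varphi_k'-\sigma|\leq C_0|\sigma|,\qquad\Big|\sum_{k=m}^{m+\ell-1}(\varphi_k'-\sigma)\Big|\leq\frac{\ell|\sigma|}{K}\quad(m\geq0)\]
wherever these expressions are defined. We then put $v_n=e(\varphi_0+\dots+\varphi_{n-1})$.
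\end{Definition}

The jumps of the $\varphi_k$ are arbitrary. Given $\vep>0$ and an integer $K$, let $G_N$ be the set of irrational $\alpha\in\T$ for which
\[\Pi_N(\alpha):=\prod_{i:\ q_i\leq4N,\ q_{i+1}>q_i\log K}\frac{q_{i+1}}{q_i}\leq N^\vep,\]
and put $W=2N^\vep$. For large $N$, it follows from \eqref{cf} that
\begin{equation}\label{dioph}
k\|k\alpha\|\geq1/W\quad\text{for }\alpha\in G_N,\ 0<k\leq4N .
\end{equation}

\begin{Prop}\label{bessel}
There is $K_0=K_0(J,\vep)$ such that the following holds for $K\geq K_0$.
\begin{itemize}
\item[(i)] Almost every $\alpha$ belongs to $G_N$ for all large $N$.
\item[(ii)] If $\alpha\in G_N$, $(\varphi_k)$ is $(\alpha,K)$--admissible and $I\subset[0,4N)$, then for all complex $c_n$
\[\int_0^1\cm_I(c_nv_n(x))^2\,dx\leq CW^2\sum_{n\in I}|c_n|^2,\qquad C=C(J,K,\ell,C_0).\]
\end{itemize}
\end{Prop}

\begin{proof}
There are $O(\log N)$ indices with $q_i\leq4N$, and $q_{i+1}/q_i$ exceeds the corresponding partial quotient by at most $1$. The logarithm of the first partial quotient is integrable for the Gauss measure. So (i) follows from the ergodic theorem for the Gauss map.

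Let $\mathsf B(L)$ be the least constant such that
\[\int_{x_0}^{x_0+1}\cm_I(c_nv_n(x))^2\,dx\leq\mathsf B(L)\sum_{n\in I}|c_n|^2\]
for all $x_0$, all $(c_n)$ and all intervals $I$ of at most $L$ non-negative integers. Clearly $1\leq\mathsf B(L)\leq L$ and $\mathsf B(L)\leq\lceil L/q\rceil\mathsf B(q)$. We claim that for every denominator $q\geq q_*:=(2\pi C_0\ell K)^2$ of $\alpha$,
\begin{equation}\label{step}
\mathsf B(q)\leq CJ^2\log^2K\cdot\mathsf B(\lceil q/K\rceil),
\end{equation}
where $C$ is absolute.

Let $\#I\leq q$, $L=\lceil q/K\rceil$ and $h_0=1/(|\sigma|L)$, so that $h_0\leq1/(2q)$. Fix $x$ and $0\leq h\leq h_0$. By \eqref{cf}, at most $J$ of the functions $\varphi_k$, $k\in I$, fail to be $C^1$ on $[x,x+h_0]$. Cut $I$ after each such $k$. On each of the resulting intervals $[n_1,n_2]$, up to a unimodular factor independent of $n$,
\[v_n(x+h)=v_n(x)\,e(n\sigma h)\,e(\epsilon_n),\qquad\epsilon_n=\sum_{k=n_1}^{n-1}\int_x^{x+h}(\varphi_k'-\sigma).\]
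Let $\wt\epsilon_n=\epsilon_{n_1+\ell\lfloor(n-n_1)/\ell\rfloor}$. By admissibility, $\operatorname{Var}\wt\epsilon\leq q/(LK)\leq1$ and $|\epsilon_n-\wt\epsilon_n|\leq C_0\ell/L$. Since $q\geq q_*$, we have $2\pi C_0\ell L^{-1}\sum|c_n|\leq(\sum|c_n|^2)^{1/2}$. Hence, by \eqref{abel},
\[\cm_I(c_nv_n(x+h))\leq(J+1)(1+2\pi)\,\cm_I\big(c_nv_n(x)e(n\sigma h)\big)+\Big(\sum|c_n|^2\Big)^{1/2}.\]
Square this, average over $h\in[0,h_0]$ using Lemma~\ref{gall}, and integrate over $x\in[x_0-1,x_0+1]$. This gives \eqref{step}.

Now start from $L=4N$. If $q_i\leq L<q_{i+1}$, then $\mathsf B(L)\leq2(q_{i+1}/q_i)\mathsf B(q_i)$. If $q_i<q_*$ we stop. Otherwise we apply \eqref{step} and repeat with $\lceil q_i/K\rceil\leq2q_i/K$ in place of $L$. No index $i$ is met twice, so
\[\mathsf B(4N)\leq q_*\,(CJ^2\log^3K)^{1+\log(4N)/\log(K/2)}\,\Pi_N(\alpha).\]
It suffices to choose $K_0$ so that $CJ^2\log^3K\leq(K/2)^\vep$ for $K\geq K_0$.
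\end{proof}

\begin{Lemma}\label{dual}
Under the assumptions of Proposition~\ref{bessel}(ii), for $0<\tau\leq1$,
\[\sum_{0\leq n<4N}\ \max_{0\leq t\leq\tau}\Big|\int_0^tv_n\Big|^2\leq CW^3\tau .\]
\end{Lemma}

\begin{proof}
By duality, $\sum_n|\int_Ev_n|^2\leq CW^2|E|$ for each interval $E\subset[0,1]$. Up to a remainder of length at most $\tau/N$, the interval $[0,t]$ is a union of dyadic subintervals of $[0,\tau]$, at most one from each of the first $1+\log_2N$ generations. By the Cauchy--Schwarz inequality the sum is at most $CW^2\tau\log^2(2N)$.
\end{proof}

\section{Short oscillatory integrals}\label{secshort}
Until the end of Section~\ref{secbdd}, $f$ is a roof function satisfying \eqref{vN}. Put
\[C_1=16J+50,\quad C_2=(C_1+2)^J,\quad\gamma=\frac1{(4J+8)C_1C_2},\quad\vep=\frac\gamma{40},\quad\delta=\frac\gamma{10}.\]
Fix $K\geq K_0(J,\vep)$, put $s_0=2K/\min(|A|,|B|)$ and fix $S>s_0$. We assume that $s_0\leq|s|\leq S$ and that $N$ is large. Constants $C$ may depend on $f$, $K$ and $S$.

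We first isolate the approximate rational relations among the $b_j$. The argument is the linear case of the factorization procedure of Green and Tao \cite{GT}.

\begin{Lemma}\label{factor}
There are $M\in[N^\gamma,N^{\gamma C_2}]$, integers $\nu\leq J$, $D\geq1$, $E_{ji}$ and real numbers $v_i$, $o_j$ such that $b_j\equiv\sum_{i=0}^\nu E_{ji}v_i+o_j \pmod 1$,
\begin{equation}\label{rep}
v_0=1/D,\qquad D\leq M,\qquad|E_{ji}|\leq M,\qquad|o_j|\leq M/N,
\end{equation}
and, with $H=M^{C_1}$,
\begin{equation}\label{norel}
\|c_1v_1+\dots+c_\nu v_\nu\|>H/N\quad\text{for }c\in\Z^\nu,\ 0<|c|\leq H.
\end{equation}
\end{Lemma}

\begin{proof}
Start with $M=N^\gamma$, $\nu=J$, $D=1$ and $v_j=b_j$. If \eqref{norel} fails, then $\sum_{i\geq1} c_iv_i=l+\epsilon$ with $l\in\Z$, $|\epsilon|\leq H/N$ and, say, $c_\nu>0$. Substitute
\[v_i=c_\nu v_i'\quad(1\leq i<\nu),\qquad v_\nu=-\sum_{1\leq i<\nu}c_iv_i'+\frac l{c_\nu}+\frac\epsilon{c_\nu}.\]
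Replace $D$ by $Dc_\nu$ and reduce the rational parts modulo $1$. We obtain a representation \eqref{rep} with $\nu-1$ in place of $\nu$ and $2MH\leq M^{C_1+2}$ in place of $M$. The process stops after at most $J$ steps.
\end{proof}

Fix this $M$, which depends only on $N$ and the $b_j$, and put
\[R=M^4,\qquad\tau=R/N,\qquad\Delta=R^{10}.\]
Note that $W^{20}\leq M$ and $H^{4J+8}\leq N$.

Given $\omega$ and $z$, let $\Phi_n$ be the right-continuous piecewise affine function on $\R$ which vanishes at $0$, has slope $nA$, and for all $0\leq k<n$ and all $j$ has a jump $d_j(y+k\beta)$ at each point of $a_j-x-k\alpha+\Z$. Coinciding jumps are added. Similarly, let $\Psi_n$ have slope $nB$ and jumps $d_j^*(x+k\alpha)$ at the points of $b_j-y-k\beta+\Z$. These functions model the horizontal and vertical increments of $f^{(n)}$ at $z$. Set
\[X_n=\max_{0\leq t\leq\tau}\Big|\frac1\tau\int_0^te(s\Phi_n(h))\,dh\Big|,\qquad Y_n=\max_{0\leq t\leq\tau}\Big|\frac1\tau\int_0^te(s\Psi_n(h))\,dh\Big| .\]
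The sequences $s(\Phi_{k+1}-\Phi_k)$ and $s(\Psi_{k+1}-\Psi_k)$ are admissible with $\ell=C_0=1$. So, whatever the sizes of the jumps, Lemma~\ref{dual} gives
\begin{equation}\label{XY}
\tau\sum_{n<4N}X_n^2\leq CW^3\ \text{ if }\alpha\in G_N,\qquad\tau\sum_{n<4N}Y_n^2\leq CW^3\ \text{ if }\beta\in G_N .
\end{equation}
The aim of this section is to gain a power of $N$ for the product.

\begin{Prop}\label{annealed}
Let $\cx_N(\omega,s)=\tau\sum_{N\leq n<2N}\int_{\T^2}X_n^2Y_n^2\,dz$. Then
\[\int_{G_N\times G_N}\cx_N(\omega,s)\,d\omega\leq CW^8/M .\]
\end{Prop}

To prove it we need some preparation and two lemmas. Modify $d_j$ and $d_j^*$ on sets of measure $O(R^{-4})$ so that they become $CR^4$--Lipschitz. For each $\omega$ this changes $X_n$ and $Y_n$ only on a set of $z$ of measure $O(N\tau R^{-4})=O(R^{-3})$, so it changes $\cx_N$ by $O(R^{-2})$. In the rest of this section we use the modified jumps, and $z$ is fixed.

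We describe the jumps of $\Psi_n$ by translates of a lattice, as is customary in the study of the sequence $(k\beta)$, see e.g.\ \cite{Ma}. Let $\beta\in G_N$, and let $p/r<\beta<p'/r'$ be its neighbours in the Farey sequence of order $N$. Write $\beta=p/r+t/(rr')$ with $0<t<1$. The triple $(r,r',t)$ determines $\beta$, and $d\beta=dt/(rr')$. We have $\|r\beta\|\leq1/r'$, $\|r'\beta\|\leq1/r$ and $r+r'>N$, so \eqref{dioph} gives
\begin{equation}\label{farey}
N/(2W)\leq r,r'\leq N,\qquad rr'\geq N^2/(4W).
\end{equation}
The unimodular map
\[\cl(\xi_1,\xi_2)=\big(r\xi_1+r'\xi_2,\ -t\xi_1/r'+(1-t)\xi_2/r\big)\]
sends $\Z^2$ onto $\Lambda=\{(k,l-k\beta):k,l\in\Z\}$, and $\cl(-r',r)=(0,1)$.

Put $w_j=b_j-y$. Take any representation $w_j\equiv\sum_{i=0}^\nu E_{ji}v_i+o_j$ with $\nu\leq J+1$ which satisfies \eqref{rep}. Let $\zeta_i\in[0,1)^2$ be the fractional part of $v_i(-r',r)$. Then $\cl\zeta_i\in\Lambda+(0,v_i)$, so its first coordinate $\kappa_i$ is an integer. Put $\bk=(r,r',\kappa_0,\ldots,\kappa_\nu)$. If $\bc=(\bm,c_0,\ldots,c_\nu)\in\Z^2\times\Z^{\nu+1}$ and $|\bc|\leq\Delta$, then the point $(l,h)=\cl(\bm+\sum c_i\zeta_i)$ satisfies
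\begin{equation}\label{freq}
l=\bc\cdot\bk,\quad|l|\leq C\Delta N,\quad|h|\leq C\Delta W/N,\quad l\beta+h\equiv\sum_{i=0}^\nu c_iv_i\pmod1 .
\end{equation}

The points of $\Lambda+(0,w_j)$ are indexed by \emph{labels} $\iota=(j,\bm)$, $\bm\in\Z^2$:
\[P_\iota=(k_\iota,h_\iota)=\cl\Big(\bm+\sum_iE_{ji}\zeta_i\Big)+(0,o_j).\]
Here $k_\iota=\mathbf e_\iota\cdot\bk$ with $\mathbf e_\iota=(\bm,E_{j0},\ldots,E_{j\nu})$. The function $\Psi_n$ jumps at the points $h_\iota$ with $0\leq k_\iota<n$. Let $\cq=[-N,4N]\times[-2\tau,2\tau]$. By \eqref{dioph}, at most $CWR$ labels have $P_\iota\in\cq$. They satisfy $|\bm|\leq3R$, since $\cl^{-1}(k,h)=(k(1-t)/r-r'h,\ kt/r'+rh)$.

For $\theta\in\T^{\nu+3}$ and $n<4N$, define $Y_n(\theta)$ like $Y_n$, but with the jump $d_j^*(x+\mathbf e_\iota\cdot\theta)$ at $h_\iota$. Then $Y_n=Y_n(\alpha\bk)$, and $Y_n(\theta)^2$ has Lipschitz constant at most $CWR\cdot R^4\cdot R\leq R^7$. Taking a Fej\'er mean, we obtain a trigonometric polynomial $\mathsf p$ with frequencies $|\bc|\leq\Delta$ such that
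\begin{equation}\label{fejer}
0\leq\mathsf p\leq1,\qquad|\mathsf p(\theta)-Y_n(\theta)^2|\leq R^{-2}\quad\text{for all }\theta .
\end{equation}

The first lemma says that $X_n$ and $Y_n$ are nearly uncorrelated. Its proof is in the spirit of the double large sieve \cite{BI}.

\begin{Lemma}\label{indep}
For every $z$ and $N\leq n<2N$,
\[\int_{G_N\times G_N}X_n^2Y_n^2\,d\omega\leq\int_{G_N\times\T}X_n^2\,d\omega\int_{\T\times G_N}Y_n^2\,d\omega+CR^{-2}.\]
\end{Lemma}

\begin{proof}
Use the trivial representation $\nu=J$, $D=1$, $v_j=w_j$. Put $V(\alpha,\beta)=\mathsf p(\alpha\bk)$ for $\beta\in G_N$, and $V=0$ otherwise. By \eqref{freq},
\[V(\alpha,\beta)=\sum_{|l|\leq L}V_l(\beta)e(l\alpha),\qquad L=C\Delta N,\quad|V_l|\leq1,\]
and $V_l(\beta)=0$ unless $l\beta\in\Omega$. Here $\Omega\subset\T$ is the $C\Delta W/N$--neighbourhood of $\{\sum c_jw_j:|c|\leq\Delta\}$. It does not depend on $\beta$, and $|\Omega|\leq C\Delta^{J+1}W/N$. For $l\neq0$,
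\[\wh V(l,l')=\int_\Omega\frac1{|l|}\sum_{\beta:\ l\beta=u}V_l(\beta)e(-l'\beta)\,du .\]
Let $l'$ run over $|l|$ consecutive integers. By the discrete Parseval identity, the integrand has $\ell^2$ norm at most $1$ for each $u$. So $\wh V(l,\cdot)$ has $\ell^2$ norm at most $|\Omega|$ on this range. Therefore
\[\sum_{0<|l|\leq L}\sum_{|l'|\leq L}|\wh V(l,l')|^2\leq CL\log L\,|\Omega|^2\leq H^{2J+4}/N\leq N^{-1/2}.\]
Exchanging the coordinates, we obtain an approximation $V^*$ of $1_{G_N}(\alpha)X_n^2$ with the symmetric properties. In $\int VV^*=\sum\wh V(l,l')\overline{\wh{V^*}(l,l')}$ only terms with $|l|,|l'|\leq L$ occur. By the Cauchy--Schwarz inequality, those with $(l,l')\neq(0,0)$ contribute at most $2N^{-1/4}\leq R^{-2}$. Now apply \eqref{fejer}.
\end{proof}

The bound \eqref{XY} shows that $Y_n$ is small for most $n$. We need this for every $n$, on average over $\omega$. The idea is that dilating $(r,r')$ has the same effect as changing $n$.

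From now on, represent $w_j$ by adding the generator $-y$ to those of Lemma~\ref{factor}. Call $y$ \emph{regular} if \eqref{norel} holds for the enlarged family and $\|w_j\|>2\tau$ for all $j$. The other $y$ form a set of measure at most $CH^{J+2}/N$.

\begin{Lemma}\label{single}
If $y$ is regular and $N\leq n<2N$, then $\int_{\T\times G_N}Y_n^2\,d\omega\leq CW^5/M$.
\end{Lemma}

\begin{proof}
Discard those $\beta$ for which some $P_\iota\in\cq$ has $|k_\iota|\leq N/R^2$. Since $k_\iota=0$ is excluded by regularity, they form a set of measure $O(\tau N/R^2)=O(1/R)$. Fix $t\in(0,1)$. Let $\mathcal P$ be the set of pairs $(r,r')$ such that $(r,r',t)$ comes from one of the remaining $\beta\in G_N$. Write $\mathsf y(r,r')=\int Y_n^2\,d\alpha$. By \eqref{farey}, it suffices to show that
\begin{equation}\label{goal}
\sum_{\mathcal P}\mathsf y(r,r')\leq CW^4N^2/M .
\end{equation}

\emph{Step 1: cells.} Divide all integer pairs in $[N/(2W),N]^2$ into cells by prescribing
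\begin{itemize}
\item the residues of $r$ and $r'$ modulo $D$, and hence $\zeta_0$;
\item an interval of length $R^{-4}$ for $r'/r$ and for each coordinate of $\zeta_1,\ldots,\zeta_\nu$;
\item an interval of length $N/M^2$ for $r$.
\end{itemize}
There are at most $n_1=CD^2R^{8\nu+4}WM^2$ cells.

Consider the integers $r$ in an interval of length $L\geq N/R^4$ and in a given class modulo $D$. At most $CR^{-4\nu}L/D$ of them have $(rv_1,\ldots,rv_\nu)$ in a given cube of side $R^{-4}$ in $\T^\nu$. Indeed, majorize the indicator of the cube by a multiple of a translated Fej\'er kernel, with frequencies $|c|\leq R^4$ and coefficients $O(R^{-4\nu})$. By \eqref{norel} applied to $Dc$, the non-zero frequencies contribute $O(N/H)$ in total, and $H\geq DR^{4\nu+4}$.

Apply this first to $r$ and then to $r'$. It follows that a cell contains at most $n_2=CR^{-8\nu-6}N^2/D^2$ pairs with $r$ in a given interval of length $2N/R^2$. Note that
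\begin{equation}\label{count}
n_1n_2\leq CWM^2N^2/R^2 .
\end{equation}
In each cell meeting $\mathcal P$ choose a reference pair $(\wt r,\wt r')\in\mathcal P$. Objects attached to it carry a tilde. Let $(r,r')\in\mathcal P$ be in the same cell and put $\lambda=\wt r/r$, so that $|\lambda-1|\leq2W/M^2$.

\emph{Step 2: the sizes of the jumps.} Suppose that $|\bc|\leq\Delta$ and $\bc\cdot\bk=0$. By \eqref{freq}, $\|D\sum_{i\geq1}c_iv_i\|\leq D|h|\leq H/N$, so $c_1=\dots=c_\nu=0$ by \eqref{norel}. Then $h\in D^{-1}\Z$ and $|h|<1/D$, so $h=0$ and $\bm+c_0\zeta_0=0$. Conversely, these conditions on $\bc$ imply $\bc\cdot\bk=0$, and they depend only on the cell. Hence $\int\mathsf p(\alpha\bk)\,d\alpha=\int\mathsf p(\alpha\wt\bk)\,d\alpha$, and \eqref{fejer} gives
\begin{equation}\label{sizes}
\mathsf y(r,r')\leq\int_\T Y_n(\alpha\wt\bk)^2\,d\alpha+2R^{-2}.
\end{equation}

\emph{Step 3: the positions of the jumps.} Let $\iota=(j,\bm)$ with $|\bm|\leq3R$, and let $\xi=\bm+\sum E_{ji}\zeta_i$. Then $|\xi|\leq4R$, $|\xi-\wt\xi|\leq CM/R^4$ and
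\[k_\iota/r=\xi_1+(r'/r)\xi_2,\qquad r(h_\iota-o_j)=-t(r/r')\xi_1+(1-t)\xi_2 .\]
Both right-hand sides change by $O(W^2/R^3)$ when we pass to the reference pair. Thus
\begin{equation}\label{close}
|\wt k_\iota-\lambda k_\iota|\leq\frac N{2R^2},\qquad|h_\iota-\lambda\wt h_\iota|\leq\frac{CW^3}{R^3N}+|\lambda-1||o_j|\leq\frac{CW}{MN}.
\end{equation}
Call an integer $\wt n\in[0,4N)$ \emph{safe} if $|\wt k_\iota-\wt n|>N/R^2$ whenever $\wt P_\iota\in\cq$. At most $CWN/R$ integers are not safe. Suppose that $\wt n$ is safe and
\begin{equation}\label{match}
|\wt n-\lambda n|\leq N/(2R^2).
\end{equation}
Let $\mathcal I=\{\iota:\wt P_\iota\in\cq,\ 0\leq\wt k_\iota<\wt n\}$. Recall that $|\wt k_\iota|>N/R^2$ whenever $\wt P_\iota\in\cq$. By \eqref{close}, each $\iota\in\mathcal I$ has $0\leq k_\iota<n$, and each label with $P_\iota\in[0,n)\times[0,\tau]$ belongs to $\mathcal I$.

So for any $\theta$, the phases defining $Y_n(\theta)$ and $\wt Y_{\wt n}(\theta)$ are given on $[0,\tau]$, up to additive constants, by
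\[nBh+\sum_{\iota\in\mathcal I,\ h_\iota\leq h}d_j^*(x+\mathbf e_\iota\cdot\theta)\quad\text{and}\quad\wt nBh+\sum_{\iota\in\mathcal I,\ \wt h_\iota\leq h}d_j^*(x+\mathbf e_\iota\cdot\theta).\]
Substitute $\lambda h$ for $h$ in the first one. The linear terms then differ by $O(1/R)$. By \eqref{close}, the sums agree outside a set of measure $CWR\cdot W/(MN)=CW^2\tau/M$. Hence
\begin{equation}\label{positions}
Y_n(\theta)\leq\wt Y_{\wt n}(\theta)+CW^2/M\quad\text{for all }\theta .
\end{equation}

\emph{Step 4: summation.} Put $\phi(\wt n)=\int\wt Y_{\wt n}(\alpha\wt\bk)^2\,d\alpha$ if $\wt n$ is safe, and $\phi(\wt n)=1$ otherwise. By \eqref{XY}, $\sum_{\wt n<4N}\phi(\wt n)\leq CW^3N/R$. By \eqref{sizes} and \eqref{positions},
\[\mathsf y(r,r')\leq\phi(\wt n)+CW^2/M\]
for each of the at least $N/(2R^2)$ integers $\wt n$ satisfying \eqref{match}. For a given $\wt n$, condition \eqref{match} confines $r$ to an interval of length $2N/R^2$, because $r\mapsto n\wt r/r$ has derivative at most $-1/2$ on the cell. So it holds for at most $n_2$ pairs of the cell. Averaging over $\wt n$, summing over pairs and using \eqref{count}, we get
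\[\sum_{\mathcal P}\mathsf y(r,r')\leq\frac{CW^2N^2}M+n_1n_2\,\frac{2R^2}N\cdot\frac{CW^3N}R\leq\frac{CW^2N^2}M+\frac{CW^4N^2}{M^2}.\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{annealed}]
For regular $y$, Lemmas~\ref{indep} and \ref{single} together with \eqref{XY} give
\[\tau\sum_{N\leq n<2N}\int_{G_N\times G_N}X_n^2Y_n^2\,d\omega\leq CW^3\cdot W^5/M+C/R .\]
Integrate over $z$. The remaining $y$ contribute at most $CRH^{J+2}/N\leq C/M$.
\end{proof}

\section{Lebesgue spectrum at high frequencies}\label{secleb}

\begin{Th}\label{main}
Let $f$ be a roof function satisfying \eqref{vN}. For almost every $(\alpha,\beta)\in\T^2$, the special flow $T^f$ has countable Lebesgue spectrum on $\{|s|>s_0\}$. Here $s_0=2K/\min(|A|,|B|)$, and $K$ depends only on $J$.
\end{Th}

Put $g=\nabla f-(A,B)$. We will use only the ergodicity of $T$, the condition $\omega\in G_N\times G_N$, and the inequalities
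\begin{equation}\label{good}
\int_{s_0\leq|s|\leq S}\cx_N\,ds\leq\frac{N^{-\delta}}{W^{10}},\qquad\sum_{0\leq n<2N}\|g^{(n)}\|_2^2\leq N^{15/8},\qquad\cd_N\leq N^{\delta/4}.
\end{equation}

\begin{Lemma}\label{rare}
The set of $\omega\in G_N\times G_N$ for which some left-hand side in \eqref{good} exceeds half of the right-hand side has measure at most $CN^{-\delta/8}$.
\end{Lemma}

\begin{proof}
For the first and the third inequality, apply Markov's inequality to Proposition~\ref{annealed} and to \eqref{etk}. For the second, write $g=g_1+g_2$, where $g_1$ contains the frequencies $0<|k|\leq N^{1/7}$. Off a set of measure $O(N^{-1/7})$, all these frequencies satisfy $\|k\cdot\omega\|\geq N^{-3/7}$, and then $\|g_1^{(n)}\|_2^2\leq CN^{6/7}$. By \eqref{tail}, $\int\|g_2^{(n)}\|_2^2\,d\omega=n\|g_2\|_2^2\leq CN^{6/7}$. So the exceptional set has measure $O(N^{-1/56})$.
\end{proof}

\begin{Prop}\label{decay}
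Suppose that $T$ is ergodic, $\omega\in G_N\times G_N$ and \eqref{good} holds. Then for $|l|\leq N^{2/3}$,
\[\int_{s_0\leq|s|\leq S}\ \sum_{N\leq|n|<2N}|\wh u_{n,s}(l)|^2\,ds\leq CN^{-\delta},\]
where $C$ may depend on $\omega$ but not on $N$ or $l$.
\end{Prop}

\begin{proof}
Since $|\wh u_{-n,s}(l)|=|\wh u_{n,-s}(l)|$, we consider only $n>0$. For $h\in[0,\tau]^2$, look at the difference
\[f(z+h)-f(z)-\Phi_1(h_1)-\Psi_1(h_2)-g(z)\cdot h .\]
It is $O(\tau^2)$, $O(\tau)$ or $O(1)$ according as the square $z+[0,\tau]^2$ meets none, one or two of the lines of discontinuity. So its $L^1(dz)$ norm is $O(\tau^2)$. Summing along the orbit,
\[\|f^{(n)}(z+h)-f^{(n)}(z)-\Phi_n(h_1)-\Psi_n(h_2)\|_{L^1(dz)}\leq C\big(N\tau^2+\tau\|g^{(n)}\|_2\big).\]
In the integral defining $\wh u_n(l)$, replace $z$ by $z+h$ and average over $h$. We obtain $\wh u_n(l)=\mathsf u_n+O(N\tau^2+\tau\|g^{(n)}\|_2)$, where
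\[\mathsf u_n=\int_{\T^2}u_n(z)e(-l\cdot z)\,\xi_n(z)\eta_n(z)\,dz,\]
\[\xi_n=\frac1\tau\int_0^\tau e(s\Phi_n(h)-l_1h)\,dh,\qquad\eta_n=\frac1\tau\int_0^\tau e(s\Psi_n(h)-l_2h)\,dh .\]
By \eqref{good}, the squares of the errors add up to $O(R^4/N+R^2N^{-1/8})=O(N^{-1/16})$.

Divide $[N,2N)$ into intervals $I$ with $1/(2\tau)\leq\#I\leq1/\tau$, and fix $n\in I$. By \eqref{dioph}, the functions $\Phi_{k+1}-\Phi_k$, $k\in I$, have altogether at most $J(W+1)$ jumps in $(0,\tau]$. Also $|l|\leq1/\tau$. So for $k\in I$ the function $e(s(\Phi_k-\Phi_n)(h)-l_1h)$ has $BV$ norm $O(W)$ on $[0,\tau]$, and integration by parts gives $|\xi_k|\leq CWX_n$. If $\Phi_{k+1}-\Phi_k$ has no jump in $(0,\tau]$, then $\xi_{k+1}-\xi_k$ is the same integral with the extra factor $e(sAh)-1$, and so $|\xi_{k+1}-\xi_k|\leq C\tau WX_n$. It follows that
\[\|(\xi_k)_{k\in I}\|_{BV}\leq CW^2X_n,\quad\text{and likewise}\quad\|(\eta_k)_{k\in I}\|_{BV}\leq CW^2Y_n .\]

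Since $f_x$ is Riemann integrable and $T$ is uniquely ergodic, $f_x^{(\ell)}/\ell\to A$ uniformly. Hence the functions $\varphi_k(x)=sf(x+k\alpha,y+k\beta)$ are $(\alpha,K)$--admissible with $\sigma=sA$, and with $\ell$ and $C_0$ independent of $y$ and $s$. If $\sum_{k\in I}|c_k|^2=1$, then \eqref{abel} and Proposition~\ref{bessel} give
\[\Big|\sum_{k\in I}c_k\mathsf u_k\Big|\leq CW^4\int_{\T^2}\cm_I(c_ku_k(z))\,X_nY_n\,dz\leq CW^5\Big(\int_{\T^2}X_n^2Y_n^2\,dz\Big)^{1/2}.\]
Thus $\sum_{k\in I}|\mathsf u_k|^2\leq CW^{10}\int X_n^2Y_n^2\,dz$ for every $n\in I$. Averaging over $n\in I$ and summing over $I$, we get $\sum_{N\leq k<2N}|\mathsf u_k|^2\leq CW^{10}\cx_N$. It remains to use \eqref{good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{bessel}(i), Lemma~\ref{rare} and the Borel--Cantelli lemma, almost every $\omega$ satisfies the assumptions of Proposition~\ref{decay} for every integer $S>s_0$ and all large $N$. Fix such an $\omega$ and a function $\psi$ with $\wh\psi\in C_c^\infty(\{s_0<|s|<S\})$. Put
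\[\Theta_N(l)=\sup_{|c_n|\leq1}\Big\|\sum_{N\leq|n|<2N}c_n\rho_{n,l}\Big\|_{L^2(\R)} .\]
By \eqref{koksma} and \eqref{good}, the $L^2$ norm of $\rho_{n,l}$ outside the interval $|t-n\bar f|\leq N^{\delta/2}$ is $O(N^{-2})$. Each $t$ lies in $O(N^{\delta/2})$ of these intervals. Hence
\begin{equation}\label{theta}
\Theta_N(l)\leq CN^{\delta/4}\Big(\sum_{N\leq|n|<2N}\|\rho_{n,l}\|_2^2\Big)^{1/2}+C/N .
\end{equation}
By \eqref{rhohat} and Proposition~\ref{decay},
\begin{equation}\label{theta2}
\Theta_N(l)\leq CN^{-\delta/4}\quad\text{for }|l|\leq N^{2/3}.
\end{equation}
So the series \eqref{corr} converges in $L^2(\R)$. The joint spectral measure of $F_{m,\psi}$ and $F_{m',\psi}$ therefore has a density $\mathsf D_{m,m'}\in L^2(\R)$. This proves that the spectrum on $\{|s|>s_0\}$ is absolutely continuous.

It remains to show that the multiplicity is infinite at Lebesgue almost every such $s$. For $P\in\N$, consider the non-negative definite matrix $\mathsf D(s)=(\mathsf D_{m,m'}(s))$ with $m,m'\in\{1,\ldots,P\}^2$. For almost every $s$ it is the Gram matrix of vectors in the fibre over $s$ of the spectral representation. Hence the multiplicity at $s$ is at least $\operatorname{rank}\mathsf D(s)$. Moreover,
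\begin{equation}\label{rank}
\big(P^{-2}\operatorname{tr}\mathsf D(s)\big)^2\leq\operatorname{rank}\mathsf D(s)\cdot P^{-4}\sum_{m,m'}|\mathsf D_{m,m'}(s)|^2 .
\end{equation}
For $n\neq0$ we have $P^{-2}\sum_me(nm\cdot\omega)\to0$ as $P\to\infty$. By \eqref{corr} and \eqref{theta2}, it follows that $P^{-2}\operatorname{tr}\mathsf D\to|\wh\psi|^2$ in $L^2(\R)$.

Let $\langle\cdot\rangle_P$ denote the quadratic mean over the pairs $(m,m')$. By \eqref{rhohat} and Parseval's identity, $\sum_l\|\rho_{n,l}\|_2^2=\|\wh\psi\|_4^4$. So $\langle\|\rho_{n,m-m'}\|_2\rangle_P\leq C/P$ for all $n$. In particular, $\langle\Theta_N(m-m')\rangle_P\to0$ for each fixed $N$. Furthermore, $\langle\Theta_N(m-m')\rangle_P\leq CN^{-\delta/4}$ for all $P$: use \eqref{theta} if $P\geq N^{2/3}$, and \eqref{theta2} otherwise. By Minkowski's inequality and dominated convergence in the sum over $N$,
\[P^{-4}\sum_{m,m'}\|\mathsf D_{m,m'}\|_2^2\to0 .\]
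Passing to a subsequence, we see from \eqref{rank} that $\operatorname{rank}\mathsf D(s)\to\infty$ for almost every $s$ with $\wh\psi(s)\neq0$. Since $S$ and $\psi$ are arbitrary, the proof is complete.
\end{proof}

\section{Rotations with bounded partial quotients}\label{secbdd}
The exceptional sets in Lemma~\ref{rare} are polynomially small. This allows us to replace Lebesgue measure by measures of nearly full dimension.

\begin{Th}\label{bounded}
Let $f$ be a roof function satisfying \eqref{vN}. Consider the pairs $(\alpha,\beta)$ of numbers with bounded partial quotients such that $T$ is ergodic and $T^f$ has countable Lebesgue spectrum outside some bounded interval. They form a set of Hausdorff dimension $2$.
\end{Th}

\begin{proof}
Let $0<\eta<\delta/200$. By Jarn\'{\i}k's theorem \cite{Ja}, the dimension of the set of numbers with all partial quotients at most $a$ tends to $1$ as $a\to\infty$. By Frostman's lemma, for some $a$ this set carries a probability measure $\mu$ with $\mu(E)\leq C|E|^{1-\eta}$ for all intervals $E$. Take $K\geq K_0$ with $\log K>a+1$; this does not affect $\gamma$, $\vep$ or $\delta$. For large $N$, an irrational within $N^{-10}$ of a point of $\operatorname{supp}\mu$ has the same denominators as that point, up to and including the first one exceeding $4N$. So it belongs to $G_N$.

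Move $\omega$ by at most $N^{-10}$. The points $k\omega$, $k\leq2N$, move by $O(N^{-9})$. Hence $\cd_N$ changes by $O(N^{-8})$, and $g\circ T^k$ changes by $O(N^{-9/2})$ in $L^2$. Off a set of $z$ of measure $O(N^{-8})$, the positions and sizes of the jumps of $\Phi_n$ and $\Psi_n$ change by $O(N^{-9})$, so $X_n$ and $Y_n$ change by $O(N^{-7})$. Thus all left-hand sides in \eqref{good} change by $O(1/N)$.

Divide $\T^2$ into squares of side $N^{-10}$. If \eqref{good} fails at a point of $(\operatorname{supp}\mu)^2$, then almost all of its square lies in the set of Lemma~\ref{rare}. There are at most $CN^{20-\delta/8}$ such squares, and their total $\mu\otimes\mu$ measure is at most $CN^{20\eta-\delta/8}$. This is summable over powers of $2$. As $\mu$ has no atoms, $T$ is ergodic for $\mu\otimes\mu$--almost every $\omega$. So the proof of Theorem~\ref{main} applies to $\mu\otimes\mu$--almost every $\omega$, and hence on a set of dimension at least $2-2\eta$.
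\end{proof}

\begin{Example}
Let $f(x,y)=a\{x\}+b\{y\}+c$ be a roof function with $a/b$ irrational. By \cite[Theorem 7.4]{FL2}, the flows given by Theorem~\ref{bounded} have the weak Ratner property. Thus the class studied there contains flows with a Lebesgue component of infinite multiplicity.
\end{Example}

\section{Singular spectrum at low frequencies}\label{secsing}
The next theorem does not require \eqref{vN}.

\begin{Th}\label{sing}
Let $f$ be a roof function whose jumps $d_j$ and $d_j^*$ are continuous on $\T$. For almost every $(\alpha,\beta)$ there is $s_1>0$ such that the spectrum of $T^f$ on $(-s_1,s_1)$ is purely singular.
\end{Th}

As in \cite{BS}, we deduce singularity from slow growth of twisted Birkhoff sums. To estimate them, we approximate $f-\bar f$ by a coboundary and control the transfer function in a multiplier norm. Let $\|\phi\|_*$ be the norm of convolution with $\wh\phi$ on $\ell^{3/2}(\Z^2)$. This is a Banach algebra norm, and $\|\wh\phi\|_{3/2}\leq\|\phi\|_*\leq\|\wh\phi\|_1$.

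Let $\varsigma(x)=\frac12-\{x\}$. A smooth dyadic partition of unity gives $\varsigma=\sum_Q\varsigma_Q$, where $Q=1,2,4,\ldots$, the functions $\varsigma_Q$ are real, and $\wh\varsigma_Q(k)=Q^{-1}w(k/Q)$. Here $w$ is a fixed smooth function supported in $\{1/2\leq|t|\leq2\}$.

\begin{Lemma}\label{piece}
Let $\phi(x,y)=\varsigma_Q(x-a)d(y)$, where $d$ is real, continuous and piecewise $C^2$. For almost every $\omega$ there are real functions $\Gamma'$ and $\Gamma''$ with $\phi=(\Gamma'+\Gamma'')-(\Gamma'+\Gamma'')\circ T$, and
\[\int_{\T^2}\Big(\|\Gamma'\|_*+\sum_k|\wh{\Gamma''}(k)|^{2/3}\Big)\,d\omega\leq C\]
with $C$ independent of $Q$.
\end{Lemma}

\begin{proof}
Put $\Gamma'=Q^{-1}\sum_{m=0}^{Q-1}\phi^{(m)}$. Then $\Gamma'-\Gamma'\circ T=\phi-\phi^{(Q)}/Q$. Define $\Gamma''$ by solving $\Gamma''-\Gamma''\circ T=\phi^{(Q)}/Q$ in Fourier series. Its coefficients vanish unless $0<|k_1|\leq2Q$. Since $|\wh d(k_2)|\leq C(1+|k_2|)^{-2}$, they satisfy
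\[|\wh{\Gamma''}(k)|\leq C(1+|k_2|)^{-2}\min\big((Q\|k\cdot\omega\|)^{-1},(Q\|k\cdot\omega\|)^{-2}\big).\]
The power $2/3$ of the minimum has integral $O(1/Q)$. This gives the bound for $\Gamma''$.

We have $\wh{\Gamma'}(k)=\wh\phi(k)\Upsilon(k\cdot\omega)$, where $\Upsilon(t)=Q^{-1}\sum_{0\leq n<m<Q}e(nt)$. As $\wh d$ is summable, it suffices to bound on $\ell^{3/2}(\Z)$, uniformly in $\theta$, the matrix
\[Q^{-1}w((k-k')/Q)\,\Upsilon((k-k')\alpha+\theta).\]
It vanishes for $|k-k'|>2Q$, so we may restrict $k$ and $k'$ to an interval of length $5Q$. We may then drop the factor $w$, by writing it as a Fourier integral.

For $k$ in this interval, an arc of length $1/Q$ contains at most
\[n_Q=\#\{0\leq k\leq5Q:\|k\alpha\|\leq1/Q\}\]
of the points $k\alpha$. By Bernstein's inequality, each trigonometric polynomial $V$ of degree at most $Q$ satisfies
\begin{equation}\label{sample}
\sum_k|V(k\alpha+\theta)|^p\leq Cn_QQ\,\|V\|_p^p,\qquad p\in\{3/2,3\}.
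\end{equation}
Convolution with $\Upsilon$ is an average of partial sum operators. By the theorem of M.~Riesz \cite{Zy}, it is bounded on $L^3(\T)$ uniformly in $Q$. Let $V(t)=\sum_{k'}c_{k'}\Upsilon(t-k'\alpha)$. Duality and \eqref{sample} with $p=3$ give $\|V\|_{3/2}\leq C(n_QQ)^{1/3}\|c\|_{3/2}$. Then \eqref{sample} with $p=3/2$ bounds the $\ell^{3/2}$ norm of $(V(k\alpha+\theta))_k$ by $Cn_QQ\|c\|_{3/2}$. Hence $\|\Gamma'\|_*\leq Cn_Q$. Finally, $\int n_Q\,d\alpha\leq11$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sing}]
Since the jumps are continuous,
\[f=\bar f+f_0+\sum_j\varsigma(x-a_j)d_j(y)+\sum_j\varsigma(y-b_j)d_j^*(x),\]
where $f_0$ is continuous, piecewise $C^2$ and of zero mean. By \eqref{tail} applied to $\nabla f_0$, we have $\sum_{|k|>L}|\wh f_0(k)|^2\leq CL^{-3}$. H\"older's inequality on dyadic blocks gives $\sum|\wh f_0(k)|^{9/10}<\infty$. So $\sum_{k\neq0}(|\wh f_0(k)|/\|k\cdot\omega\|)^{9/10}$ is integrable in $\omega$. Hence, for almost every $\omega$, $f_0=\Gamma_0-\Gamma_0\circ T$ with $\Gamma_0$ real and $\|\Gamma_0\|_*<\infty$.

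Replace $\varsigma$ by $\sum_{Q\leq N^4}\varsigma_Q$, at the cost of $O(N^{-2})$ in $L^2$. Apply Lemma~\ref{piece}, or its symmetric version, to each of the resulting $O(\log N)$ terms. Let $\Gamma$ be the sum of $\Gamma_0$ and all the $\Gamma'$ and $\Gamma''$. Then
\begin{equation}\label{cob}
\|f^{(n)}-n\bar f-\Gamma+\Gamma\circ T^n\|_2\leq C/N\quad\text{for }0\leq n\leq N .
\end{equation}
Let $Z_N(\omega)$ be the sum of the corresponding integrands from Lemma~\ref{piece}. By Fatou's lemma, for almost every $\omega$ we have $Z_N\leq C(\omega)\log N$ for infinitely many $N$. By \eqref{etk}, we may also assume that $\cd_N\leq N^{1/4}$ for large $N$. Fix $\omega$ and consider only these $N$. Constants may now depend on $\omega$.

The Fourier coefficients of $e(\lambda\cos2\pi t)$ have $\ell^1$ norm at most $1+C|\lambda|\leq\exp(C|\lambda|^{2/3})$. Apply this to each term of the Fourier series of each $\Gamma''$, and use $\|e(s\Gamma')\|_*\leq\exp(2\pi|s|\,\|\Gamma'\|_*)$. If $s_1=s_1(f,\omega)\leq1$ is small enough, then
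\[\|e(s\Gamma)\|_*\leq C\exp(Cs_1^{2/3}Z_N)\leq CN^{1/20}\quad\text{for }|s|\leq s_1 .\]
Also $\|\Gamma\|_*\leq C+Z_N+Z_N^{3/2}\leq C\log^2N$. Let $c_k$ be the maximum over $|s|\leq s_1$ of the modulus of the $k$--th Fourier coefficient of $e(s\Gamma)$. Integrating the derivative in $s$, we obtain
\[\|c\|_{3/2}\leq1+2\pi\int_{-s_1}^{s_1}\|\Gamma e(s\Gamma)\|_*\,ds\leq CN^{1/10}.\]

Fix $m\in\Z^2$ and put $\Sigma_N(z,s)=\sum_{n=0}^{N-1}e(m\cdot T^nz+sf^{(n)}(z))$. By \eqref{cob}, Parseval's identity and the inequality $\|\cdot\|_{\ell^2}\leq\|\cdot\|_{\ell^{3/2}}$, for $|s|\leq s_1$ we have
\[\|\Sigma_N(\cdot,s)\|_2^{3/2}\leq C+C\sum_kc_k^{3/2}\Big|\sum_{n=0}^{N-1}e\big(ns\bar f+n(k+m)\cdot\omega\big)\Big|^{3/2}.\]
Therefore
\[\int_{-s_1}^{s_1}\|\Sigma_N(\cdot,s)\|_2^{3/2}\,ds\leq CN^{3/20+1/2}=o(N^{3/4}).\]
So $N^{-1}\|\Sigma_N(\cdot,s)\|_2^2\to0$ in measure on $(-s_1,s_1)$ along our sequence of $N$.

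Let $F=F_{m,\psi}$ with $\psi\in C_c^\infty(\R)$. By \eqref{koksma}, uniformly for $0\leq r<f(z)$,
\[\int_0^{N\bar f}e(st)\,U_tF(z,r)\,dt=e(-sr)\wh\psi(-s)\,\Sigma_N(z,s)+O(N^{1/4}).\]
The squared $L^2$ norm of the left-hand side, divided by $N\bar f$, is a Fej\'er mean of $\sigma_F$ at $-s$. Fej\'er means of a finite measure converge almost everywhere to the density of its absolutely continuous part. This density thus vanishes almost everywhere on $(-s_1,s_1)$. The functions $F$ span a dense subspace, and $s_1$ does not depend on $F$. The theorem follows.
\end{proof}

\begin{Cor}\label{mixed}
Let $f$ be a roof function with continuous jumps which satisfies \eqref{vN}, for example $f(x,y)=a\{x\}+b\{y\}+c$ with $ab\neq0$. For almost every rotation there are $0<s_1\leq s_0$ such that the spectrum of $T^f$ is non-trivial and purely singular continuous on $\{0<|s|<s_1\}$, and countable Lebesgue on $\{|s|>s_0\}$.
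\end{Cor}

\begin{proof}
The flow is weakly mixing by \cite[Theorem 3.2]{FL2}, so it has no non-zero eigenvalues. Take $\psi\neq0$ with $\wh\psi\in C_c^\infty((0,s_1))$. By \eqref{corr}, the mean of $\|F_{m,\psi}\|_2^2$ over $m\in\{1,\ldots,P\}^2$ tends to $\|\psi\|_2^2$. So $\mathcal H((0,s_1))\neq\{0\}$. Now apply Theorems~\ref{main} and \ref{sing}.
\end{proof}

\section{Remarks}\label{secrem}
Theorem~\ref{main} does not extend to all ergodic rotations, even to all those with bounded partial quotients. Indeed, suppose that $f=f_1(x)+f_2(y)$ and that $\alpha$ and $\beta$ have infinitely many common denominators. Then $T^f$ is spectrally disjoint from all mixing flows, and there are such pairs with bounded partial quotients \cite[Sections 8 and 10]{FL2}.

Our results do not determine the spectrum at all frequencies, and they do not decide whether the flows are mixing. We end with three questions.

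\vspace{1ex}

1) {\em What is the spectral type on $\{s_1\leq|s|\leq s_0\}$ in Corollary~\ref{mixed}? Is there a single critical frequency?}

\vspace{1ex}

2) {\em Suppose that $f$ satisfies \eqref{vN} and some jump $d_j$ is discontinuous. Does $T^f$ have countable Lebesgue spectrum on $\R\setminus\{0\}$ for almost every rotation?} For such $f$ a dyadic decomposition as in Section~\ref{secsing} has about $\log^2N$ terms instead of $\log N$, and the proof of singularity breaks down.

\vspace{1ex}

3) {\em Does the conclusion of Theorem~\ref{main} hold for an explicit rotation, such as $(\sqrt2,\sqrt3)$?}

\end{document}
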